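# On the small angle limits for asymptotically log Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheltsov and Rubinstein conjectured that the Kähler–Einstein edge metrics on an asymptotically log Fano variety with irreducible boundary converge to a generalized Kähler–Einstein metric as the cone angle tends to zero. We prove the remaining cases of this conjecture in dimension 2, and we show that the convergence fails in every dimension at least 3. For the surfaces of type (I.9B.$n$), the limit is selected by an explicit balancing condition. In the three-dimensional counterexample, the metrics converge to the current of integration along a divisor. In all dimensions, we determine the Gromov–Hausdorff limit whenever the conjectured convergence holds.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $d$, and let $D\subset X$ be a smooth prime divisor. Following [CR], we call $(X,D)$ *asymptotically log Fano* if $-(K_X+(1-\beta)D)$ is ample for all small $\beta>0$. Then $H:=-(K_X+D)$ is semiample and defines the *anti-log-canonical morphism* $\eta\colon X\to Z$. A *KEE metric* is a Kähler edge metric $\omega_\beta$ with
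$$\operatorname{Ric}\omega_\beta=\omega_\beta+2\pi(1-\beta)[D].$$
Cheltsov and Rubinstein [CR, Conjectures 1.8 and 1.11] made three predictions about these metrics.

- **(A)** If $\dim Z=d$, there are no KEE metrics with small angles.
- **(B)** If $\dim Z<d$, there are KEE metrics with all small angles.
- **(C)** As $\beta\to0$, these metrics converge in an appropriate sense to a generalized Kähler–Einstein metric on $X\setminus D$, which is Calabi–Yau along the general fibers of $\eta$. For conic bundle surfaces, the fibers become cylinders.

Prediction (A) is a theorem [F16], and (B) has counterexamples [FLSZZ]. The existence problem for surfaces was completed by Fujita's computation of the delta-invariants [F19].

**Theorem 1.1** ([CR, CRZ, FLSZZ, F19]). *If $d=2$ and $\dim Z=1$, then $(X,D)$ has one of the following types.*

- (I.3A) *$X$ is the blowup of $\mathbb P^2$ at a point outside a smooth conic, and $D$ is the pullback of the conic.*
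- (I.4B) *$X=\mathbb P^1_z\times\mathbb P^1_w$ and $D=\{z=w^2\}$.*
- (I.9B.$n$) *The previous pair is blown up at $n\geq1$ points of the boundary with distinct first coordinates $z_1,\dots,z_n$.*

*KEE metrics exist for all small rational $\beta$, except for the pairs of type* (I.9B.$n$) *with $n\le2$ and exactly one $z_i$ in $\{0,\infty\}$.*

The geometric reason for proposing (B) was (C), and (C) is the subject of this article. Biquard and Guenancia [BG] proved it when $Z$ is a point. For $\dim Z>0$, its analogue was verified for metrics given by the Calabi ansatz, with two boundary components [RZ, JRZ].

From now on we assume $0<k:=\dim Z<d$, and we set $r:=d-k$ and $dd^c:=\sqrt{-1}\partial\bar\partial$. The limit is not defined precisely in [CR], which refers to the metrics of Song and Tian. We use the corresponding notion.

Fix a multiple $\omega_0$ of a Fubini–Study form on $Z$ whose pullback represents $2\pi c_1(H)$. Pullbacks by $\eta$ will often be omitted. Since $-K_D=H|_D$, there is a volume form $\nu$ on $D$ with Ricci form $\omega_0$. A *twisted Kähler–Einstein metric* is a positive current $\omega_Z=\omega_0+dd^c\psi$ on $Z$ with $\psi$ bounded and
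$$\omega_Z^k=\mathrm{const}\cdot e^{-\psi}\,\eta_*\nu .$$
On a dense Zariski open set $Z^\circ$, it is a Kähler metric whose Ricci form is $\omega_Z$ plus the Weil–Petersson form of $D\to Z$. We read (C) as asserting that $\omega_\beta\to\eta^*\omega_Z$ for such a metric, up to automorphisms of $(X,D)$, and that the rescaled fibers become Calabi–Yau.

Let $D\to\tilde Z\to Z$ be the Stein factorization. If $r\ge2$, then $\tilde Z=Z$, because $D$ is $\eta$-ample. If $r=1$, then $\tilde Z\to Z$ is a double cover with involution $\iota$. Let $\tilde Z^\circ$ be the preimage of $Z^\circ$, and let $\hat Z$ be its metric completion. We set
$$Y(\omega_Z):=\begin{cases}\hat Z\times\big[0,\ \pi/\sqrt{2r+2}\,\big]&\text{if }r\ge2,\\ \big(\hat Z\times[-\pi/2,\pi/2]\big)/(\iota,-1)&\text{if }r=1.\end{cases}$$

**Theorem 1.2 (Main Theorem).**

**(1)** *Suppose that $\beta_j\to0$ and that KEE metrics $\omega_{\beta_j}$ converge as currents to $\eta^*\omega_Z$, where $\omega_Z$ is twisted Kähler–Einstein. Then $(X,\omega_{\beta_j})$ converges to $Y(\omega_Z)$ in the Gromov–Hausdorff sense.*

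*If $r=1$, the convergence of forms is smooth on $\eta^{-1}(Z^\circ)\setminus D$. Moreover, on each fiber $\mathbb C^*_w$ of this set, $\beta_j^{-2}\omega_{\beta_j}$ converges smoothly to the cylinder $\sqrt{-1}\,dw\wedge d\bar w/(2|w|^2)$.*

**(2)** *Prediction* (C) *holds for every surface in Theorem 1.1 apart from the stated exceptions. More precisely, let $z=0,\infty$ be the branch points of $D\to Z$, and set $\omega^a:=2dd^c\log(a+|z|)$ for $a>0$.*

- *For type* (I.9B.$n$) *with $\{z_1,\dots,z_n\}\neq\{0,\infty\}$, we have $\omega_\beta\to\eta^*\omega^a$, where $a$ is the unique positive solution of*
$$\sum_{i=1}^n\frac{a-|z_i|}{a+|z_i|}=0.\tag{1.1}$$
*A term with $z_i=\infty$ is read as $-1$.*
- *In the other cases, $\omega_\beta\to\eta^*\omega^1$ after pulling back by suitable automorphisms.*

*The Gromov–Hausdorff limit is always $(S^2\times[-\pi/2,\pi/2])/(\iota,-1)$, where $\iota$ is a half turn of the unit sphere.*

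**(3)** *Prediction* (C) *fails in every dimension $d\ge3$. For $d=3$, let $X$ be the blowup of $\mathbb P^1_x\times\mathbb P^1_y\times\mathbb P^1_w$ along $\{y=\infty,\ w=0\}$, and let $D$ be the strict transform of*
$$\{x(1+w^2)+yw+xyw^2=0\}.$$
*This pair is asymptotically log Fano and has KEE metrics for all small $\beta$, but its base has no twisted Kähler–Einstein metric. Every choice of KEE metrics satisfies*
$$\omega_\beta\longrightarrow 2\pi\big([x=0]+[y=0]\big).$$
*The Gromov–Hausdorff limit is $(\Sigma\times[-\pi/2,\pi/2])/(\iota,-1)$. Here $\Sigma$ is a Kähler–Einstein quartic del Pezzo surface with two nodes, while $\tilde Z$ has only one.*

**Remark 1.3.**

1. The space $Y(\omega_Z)$ has dimension $2k+1$. Thus the fibers lose their volume but keep a positive diameter. This extends the interval limit of [BG].
2. The threefold in (3) is the product of $\mathbb P^1$ and the del Pezzo surface of degree seven. It shows that a general form of (C) must allow the complex structure to jump.
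3. We do not study the rescaled fibers when $r\ge2$, and we do not determine the limit for every pair for which (C) fails.

The proof passes to the limit in the Ding functionals, using the variable $t=\beta\log|s|^2$, where $s$ defines $D$. The limit functional lives on $D\times(-\infty,0)$, and its minimizers split as sums (§3). This gives uniform convergence of the potentials and then metric convergence (§4). In (2) and (3), the limit functional does not determine the answer, and a term of order $\beta$ decides it (§§5–6). The combination of logarithmic charts, uniform Skoda estimates and Savin's theorem is borrowed from Y. Li's work on Calabi–Yau degenerations [LY].

## 2. Preliminaries

### 2.1. The Ding functionals

For a semipositive form $\theta$ of positive volume, let $\mathcal P(\theta)$ be the set of continuous $\theta$-psh functions. We write $\operatorname{MA}$ for the Monge–Ampère operator normalized to mass one, $E$ for its primitive with $E(0)=0$, and $J:=\sup-E$.

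Choose a Hermitian metric on $\mathcal O(D)$ with $|s|<1$, whose curvature $\chi$ satisfies $K\omega_0+\chi>0$ for some $K\geq1$. Choose a volume form $\Omega$ with Ricci form $\omega_0+\chi$. Set
$$\theta_\beta:=\omega_0+\beta\chi\ \ge(1-K\beta)\omega_0,\qquad t:=\beta\log|s|^2,\qquad \mu_\beta:=\beta|s|^{2\beta-2}\Omega,$$
$$L_\beta(\varphi):=-\log\int_Xe^{-\varphi}\mu_\beta,\qquad \mathcal D_\beta:=L_\beta-E_\beta .$$
We normalize $\nu$ to be the weak limit of $\mu_\beta$. The following facts are known.

**Proposition 2.1.**

1. ([Be13, BBEGZ, JMR, GP]) *The KEE potentials are the minimizers of $\mathcal D_\beta$ on $\mathcal P(\theta_\beta)$, or equivalently the solutions of $\operatorname{MA}(\varphi)=e^{L_\beta(\varphi)-\varphi}\mu_\beta$. A minimizer exists if $J$ is bounded on a minimizing sequence.*
2. ([Bn15]) *Any two points of $\mathcal P(\theta_\beta)$ are joined by a weak geodesic, which is continuous in the sup norm. Along it, $E_\beta$ is affine and $\mathcal D_\beta$ is convex. KEE metrics are unique up to $\operatorname{Aut}^0(X,D)$.*
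3. ([BB]) *Let $\theta$ be Kähler, and let $g\not\equiv+\infty$ be continuous with values in $(-\infty,+\infty]$. The largest $\theta$-psh function $P(g)\le g$ is continuous. The measure $\operatorname{MA}(P(g))$ is supported on $\{P(g)=g\}$ and is the derivative of $E\circ P$ at $g$.*

We also use the standard *contact inequality*: if $u\le v$ are locally bounded psh functions, then $(dd^cu)^d\le(dd^cv)^d$ on $\{u=v\}$.

The $\omega_0$-psh functions on $D$ are pulled back from $\tilde Z$, and they are decreasing limits of smooth ones [CGZ]. Let $E_0$ be the energy on $\tilde Z$. On potentials of finite energy, set
$$\mathcal D_0(\psi):=-\log\int_De^{-\psi}\nu-E_0(\psi),\qquad m=m(D):=\inf\mathcal D_0 .$$
By [Bn15], applied on $D$, this functional is convex along geodesics. Its minimizers are exactly the solutions of $\operatorname{MA}(\psi)=\mathrm{const}\cdot e^{-\psi}\nu$ on $\tilde Z$, and they are continuous [BBEGZ, EGZ]. So the twisted Kähler–Einstein potentials are the minimizers which descend to $Z$. If $r=1$, taking the midpoint of the geodesic from $\psi$ to $\iota^*\psi$ shows that $m$ can be computed with continuous potentials on $Z$.

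On a suitable resolution of $Z$, the density of $\eta_*\nu$ has the form $e^{\psi^+-\psi^-}$, with $\psi^\pm$ quasi-psh and $e^{-\psi^-}\in L^p$ for some $p>1$ [Ki]. Hence a twisted Kähler–Einstein metric is smooth and Kähler on a dense Zariski open set $Z^\circ$ [BBEGZ, Appendix B]. We shrink $Z^\circ$ so that $\eta$ and $\eta|_D$ are smooth over it.

### 2.2. Model potentials and logarithmic charts

For $0<\lambda\le1$, set
$$q(\lambda):=r(1-\lambda)^{r-1},\qquad Q(\lambda):=\int_0^\lambda(1-x)q(x)\,dx,\qquad T_0(\lambda):=-\int_\lambda^1\frac qQ\,dx .$$
Define $f$ on $(-\infty,0]$ by $f(T_0(\lambda))=T_0(\lambda)-\log Q(\lambda)$. This function is bounded and convex, and
$$f'(T_0(\lambda))=\lambda,\qquad q(f')f''=e^{t-f},\qquad\int_{-\infty}^0e^{t-f}dt=1 .$$
The metric $\frac12f''dt^2$ has total length $\int_0^1\sqrt{q/(2Q)}\,d\lambda=\pi/\sqrt{2r+2}$. If $r=1$, then $f(t)-t=2\log\cosh(t/2)+\log2$.

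Put $\hat f(\lambda):=\inf_t(f(t)-\lambda t)$. Integration by parts gives
$$c_r:=-\int_0^1q\hat f\,d\lambda=\int_0^1q\,(1+\log Q)\,d\lambda .$$

For $\psi\in\mathcal P(\omega_0)$ on $Z$, the *model potential* is
$$u_\beta(\psi):=(1-K\beta)\psi+f(t).$$
It belongs to $\mathcal P(\theta_\beta)$, since outside $D$ we have
$$\begin{aligned}\theta_\beta+dd^cu_\beta(\psi)={}&(1-K\beta)(\omega_0+dd^c\psi)+K\beta f'\omega_0\\&+\beta(1-f')(K\omega_0+\chi)+f''\sqrt{-1}\,\partial t\wedge\bar\partial t .\end{aligned}\tag{2.1}$$

**Convention.** We fix a sequence $\beta_j\to0$ and write $\theta_j,\mu_j,u_j$, and so on. When $r=1$, we also allow the boundary to move. That is, the $j$-th objects may be defined by sections $s_j\to s$ of $\mathcal O(D)$, with zero divisors $D_j$. This is needed only in §6. Constants $C$ are independent of $j$.

Near a point of $D$, take coordinates $(y,w)$, where $w$ is $s_j$ written in a local frame. A *logarithmic chart* is obtained by substituting $w=e^{\zeta/\beta_j}$, with $\operatorname{Re}\zeta<0$. Functions on $X$ become periodic in $\operatorname{Im}\zeta$, with period $2\pi\beta_j$. On compact subsets of the chart, $t\to2\operatorname{Re}\zeta$ and $\theta_j\to\omega_0|_D$ smoothly, and
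$$\mu_j=(1+o(1))\ \nu\otimes e^tdt\otimes\frac{d\arg w}{2\pi}.$$
Finitely many charts cover $\{-R\le t\le-1/R\}$ for $j\gg0$. The $\mu_j$-mass of the complement is $O(1/R)+o(1)$.

If $r=1$ and $U\Subset Z^\circ$ is a small ball, we can identify $\eta^{-1}(U)$ with $U\times\mathbb P^1_w$ so that $D_j=\{w=0,\infty\}$. These identifications may be chosen to converge. The same substitution then gives a *fiber chart* $U\times\mathbb C_\zeta$. In it, $t=-|\tau|+O(\beta_j)$, where $\tau:=2\operatorname{Re}\zeta$.

### 2.3. Uniform estimates and a formula for the energy

**Lemma 2.2.** *There is $\alpha>0$ such that every $\varphi\in\mathcal P(\theta_j)$ with $\sup\varphi=0$ satisfies*

1. $\int e^{-\alpha\varphi}\mu_j\le C$,
2. $\log\int e^{-p\varphi}\mu_j\le C_p(1+J(\varphi))$ *for every $p>0$.*

*Proof.* (1) Choose a rational map $\Pi=(x_1,\dots,x_d)\colon X\dashrightarrow(\mathbb P^1)^d$ which is étale at the generic point of $D$. We can take $x_1,\dots,x_k\in\mathbb C(Z)$ and $x_d=s\xi/\xi'$, where the sections $\xi,\xi'$ do not vanish identically on $D$. If the boundary moves, replace $s$ by $s_j$, and choose $\xi'$ with no zero in common with $s\xi$ on a general fiber. Then $\deg\Pi$ is constant for $j\gg0$.

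Let $\gamma_i$ be the Fubini–Study form of the $i$-th factor. Pushing forward through the graph, write
$$\Pi_*\theta_j=\sum a_i\gamma_i+dd^ch,\qquad\sup h=0 .$$
We have $a_i\le C$. We also have $a_d\le C\beta_j$, because $\eta$ contracts the preimage of a general line in the last direction.

The function $v:=h+\Pi_*\varphi\le0$ is $\sum a_i\gamma_i$-psh, and $v\circ\Pi\le\varphi$. Both $h$ and $\varphi$ are bounded in $L^1$. Integrating over a ball above which $\Pi$ is a covering, we get $\sup v\ge-C$.

The integrals
$$\int_{\mathbb P^1}\operatorname{dist}(x,x')^{-\beta}\,(1+\beta|x|^{2\beta-2})\,\gamma(x)$$
are bounded uniformly in $x'$ and in small $\beta$. This is seen near $x=0$ by treating separately the region $\operatorname{dist}(x,x')\le|x|/4$.

Apply the Riesz representation and Jensen's inequality in $x_d$, using $a_d\le C\beta_j$. Then apply the usual Skoda inequality to the average of $v$ over $x_d$. For some $\alpha'>0$, this gives
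$$\int e^{-\alpha'v}\,(1+\beta_j|x_d|^{2\beta_j-2})\prod\gamma_i\le C .$$
Pulling back, we obtain $\int e^{-\alpha'\varphi}|F|^2\mu_j\le C$, where $F$ is the product of $\xi'$ and the Jacobian section of $\Pi$.

The section $F$ (or its limit, if the boundary moves) does not vanish identically on $D$. Weierstrass preparation on the slices $\{w=\mathrm{const}\}$ therefore gives $\int|F|^{-\varepsilon}\mu_j\le C$ for some $\varepsilon>0$. Hölder's inequality proves (1).

(2) We use an envelope argument in the spirit of [DGL]. For $p\ge1$, put $u:=P(p\varphi)$ and $\sup u=-pS$. On the support of $\operatorname{MA}(u)$, we have $\varphi=u/p\le-S$. There the contact inequality gives $\operatorname{MA}(u)\le p^d\operatorname{MA}(u/p)\le p^d\operatorname{MA}(\varphi)$. Hence
$$S\le p^d\int(-\varphi)\operatorname{MA}(\varphi)\le(d+1)p^dJ(\varphi).$$
By (1), $\int e^{-\alpha p\varphi}\mu_j\le\int e^{-\alpha u}\mu_j\le Ce^{\alpha pS}$. ∎

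Kołodziej's boundedness and stability estimates depend on the background only through $d$ and the constants in Lemma 2.2 (1); see [Ko, EGZ] and the uniform versions in [DGG, LY]. We use them in the following form.

**Lemma 2.3.** *Let $\varphi_j\in\mathcal P(\theta_j)$, with $\sup\varphi_j$ bounded. Assume that the density of $\operatorname{MA}(\varphi_j)$ with respect to $\mu_j$ is bounded in $L^2(\mu_j)$. Then $\|\varphi_j\|_\infty\le C$. If moreover $v_j\in\mathcal P(\theta_j)$ are uniformly bounded and $\varphi_j-v_j\to0$ in $L^1(\mu_j)$, then $\varphi_j\ge v_j-o(1)$ on $X$.*

For $\varphi\in\mathcal P(\theta_\beta)$ and $0<\lambda<1$, let $\varphi^\lambda$ be the largest $\theta_{(1-\lambda)\beta}$-psh function below $\varphi-\lambda t$. Let $e_\lambda(\varphi)$ be the energy of $\varphi^\lambda|_D$ with respect to $\theta_{(1-\lambda)\beta}|_D$.

**Lemma 2.4.** *We have*
$$E_\beta(\varphi)=\int_0^1\big(e_\lambda(\varphi)-e_\lambda(0)\big)q_\beta(\lambda)\,d\lambda,\qquad q_\beta(\lambda):=d\cdot\beta\,\frac{(H+(1-\lambda)\beta D)^{d-1}\cdot D}{(H+\beta D)^d}.$$
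*Moreover, $q_\beta\to q$ uniformly as $\beta\to0$.*

*Proof.* By continuity, we may assume that $\varphi$ is smooth and strictly $\theta_\beta$-psh, and that $\beta$ is rational. Consider the Okounkov body of $H+\beta D$ for a flag starting with $D$. Its first coordinate ranges over $[0,\beta]$. Its slice at $\lambda\beta$ is the Okounkov body of $(H+(1-\lambda)\beta D)|_D$ [LM].

Let $c[\varphi]$ be Witt Nyström's Chebyshev transform [WN]. It is the normalized limit of the logarithm of the least squared sup norm of a section with a prescribed monic leading term. By his main theorem, $E_\beta(\varphi)$ is the average of $c[0]-c[\varphi]$ over the body.

Let $\lambda$ be rational. A section of $l(H+\beta D)$ vanishing to order $l\lambda\beta$ along $D$ has the form $s^{l\lambda\beta}\xi$. Its sup norm for $\varphi$ equals the sup norm of $\xi$ for $\varphi^\lambda$. Sections on $D$ extend to $X$ with a subexponential loss in this norm, by the Ohsawa–Takegoshi theorem (see [WN, §11]). Hence $c[\varphi]$ restricts on the slice to the Chebyshev transform of $\varphi^\lambda|_D$.

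Applying Witt Nyström's theorem on $D$ and integrating in $\lambda$ proves the formula. The last assertion holds because the polynomial $(H+bD)^d$ vanishes to order exactly $r$ at $b=0$. ∎

## 3. On the limit of the Ding functionals

All later arguments rest on the next theorem.

**Theorem 3.1.**

1. *For $\psi\in\mathcal P(\omega_0)$ on $Z$, we have $E_j(u_j(\psi))\to E_0(\psi)-c_r$ and $\mathcal D_j(u_j(\psi))\to\mathcal D_0(\psi)+c_r$.*
2. *Let $\varphi_j\in\mathcal P(\theta_j)$, with $\sup\varphi_j$ and $J(\varphi_j)$ bounded. Then $\liminf\mathcal D_j(\varphi_j)\ge m+c_r$.*
3. *Assume in addition that $\mathcal D_j(\varphi_j)\to m+c_r$. After passing to a subsequence, there is a twisted Kähler–Einstein potential $\psi$ with the following properties.*
   - (a) *$\varphi_j\le u_j(\psi)+o(1)$ on $X$, $\ \varphi_j-u_j(\psi)\to0$ in $L^1(\mu_j)$, and $E_j(\varphi_j)\to E_0(\psi)-c_r$. In particular, $J(\varphi_j)\to J_*(\psi):=J(\psi)+f(0)+c_r$.*
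   - (b) *There are $\tilde\varphi_j\in\mathcal P(\theta_j)$ with $\mathcal D_j(\tilde\varphi_j)\le\mathcal D_j(\varphi_j)$ and $\|\tilde\varphi_j-u_j(\psi)\|_\infty\to0$. If the $\varphi_j$ are KEE potentials, we can take $\tilde\varphi_j=\varphi_j$.*

*Proof.* We argue in six steps, passing to subsequences freely.

**Step 1.** Let $\varphi_j$ be as in (2). By Lemma 2.2, these functions are bounded in $L^1_{\rm loc}$ in the logarithmic charts. So they converge there to an $\omega_0$-psh function which is independent of $\operatorname{Im}\zeta$.

A change of chart moves $\zeta$ by $O(\beta_j)$. Thus the limits define a function $\Phi(y,t)=\Phi_t(y)$ on $D\times(-\infty,0)$. It is bounded above, and it is convex and nondecreasing in $t$. By Lemma 2.2 (2),
$$\int_Xe^{-\varphi_j}\mu_j\longrightarrow I:=\int_{-\infty}^0\int_De^{t-\Phi}\,\nu\,dt .$$
By Kiselman's minimum principle, $\hat\Phi_\lambda:=\inf_t(\Phi_t-\lambda t)$ is $\omega_0$-psh or identically $-\infty$.

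**Step 2.** We show that
$$\limsup E_j(\varphi_j)\le\int_0^1E_0(\hat\Phi_\lambda)\,q\,d\lambda.\tag{3.1}$$
Fix $\lambda$ and a smooth $\omega_0$-psh function $g>\hat\Phi_\lambda$ on $D$. Extend $g$ smoothly to $X$.

Given $y_0\in D$, choose $t_0$ with $\Phi(y_0,t_0)-\lambda t_0<g(y_0)$. By Hartogs' lemma, there is $\varepsilon>0$ such that $\varphi_j-\lambda t<g(y_0)-\varepsilon$ for $y$ near $y_0$, $2\operatorname{Re}\zeta=t_0$ and $j\gg0$. These circles bound discs in $X$ whose radii tend to zero. The maximum principle on the discs, together with the compactness of $D$, gives $\varphi_j^\lambda\le g$ on $D_j$ for $j\gg0$.

This implies $\limsup e_\lambda(\varphi_j)\le E_0(g)$, as follows.

- Suppose that the boundary is fixed. Then $(1-K\beta_j)g$ is $\theta_{(1-\lambda)\beta_j}$-psh on $D$. Expanding in powers of $\beta_j$ shows that its energy tends to $E_0(g)$.
- Suppose that the boundary moves, so $r=1$. Add $\varepsilon$ times a fixed Kähler form to the reference form. Then $g|_{D_j}$ is psh for the new form when $j\gg0$, and it dominates $\max\{\varphi_j^\lambda,\inf g\}$. Since $\int_D\omega_0^{d-1}>0$, changing the form alters the energies of these bounded functions by $O(\varepsilon)$.

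Letting $g$ decrease to $\hat\Phi_\lambda$ gives $\limsup e_\lambda(\varphi_j)\le E_0(\hat\Phi_\lambda)$. The same argument for the zero potential gives $0\le e_\lambda(0)\to0$. All these energies are bounded above uniformly in $\lambda$ and $j$. So (3.1) follows from Lemma 2.4 and Fatou's lemma.

For $\varphi_j=u_j(\psi)$, we have $\Phi=\psi+f$ and $\varphi_j^\lambda\ge(1-K\beta_j)\psi+\hat f(\lambda)$. Lemma 2.4 then gives the opposite inequality as well. This proves (1).

**Step 3.** We prove (2), assuming $m>-\infty$. The function $h(t):=-\log\int_De^{-\Phi_t}\nu$ is finite and nondecreasing. Let $T\colon(0,1)\to(-\infty,0)$ be the increasing map which pushes $q\,d\lambda$ to $I^{-1}e^{t-h}dt$. It is locally bi-Lipschitz, and
$$h(T)=T-\log I+\log(T'/q)$$
almost everywhere. By the definitions of $\hat\Phi_\lambda$ and $m$,
$$E_0(\hat\Phi_\lambda)\le E_0(\Phi_{T(\lambda)})-\lambda T(\lambda)\le h(T(\lambda))-m-\lambda T(\lambda).\tag{3.2}$$
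Since $T(1)=0$, we have $-\int(1-\lambda)Tq\,d\lambda=\int QT'd\lambda$. All integrals converge, because $e^{-h}\in L^2(e^tdt)$. Therefore
$$\liminf\mathcal D_j(\varphi_j)\ge m+\int_0^1\Big(QT'-q\log\frac{T'}q\Big)d\lambda\ge m+c_r .$$
The last step is the inequality $x-\log x\ge1$ for $x=QT'/q$.

**Step 4.** Assume the hypothesis of (3). Then $T=T_0$, and both inequalities in (3.2) are equalities for almost every $\lambda$. For such $\lambda$, the function $\Phi_{T_0(\lambda)}$ minimizes $\mathcal D_0$. Also
$$\hat\Phi_\lambda=\Phi_{T_0(\lambda)}-\lambda T_0(\lambda),$$
since two ordered potentials with the same finite energy coincide.

Thus $f'(t)$ is a subgradient of $\Phi(y,\cdot)$ at $t$, for every $y$ and almost every $t$. It follows that $\Phi=\psi+f$, where $\psi$ minimizes $\mathcal D_0$. The energies converge as claimed, since (3.1) must be an equality along every subsequence.

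If $r=1$, we must check that $\psi$ descends to $Z$. In a fiber chart, $\varphi_j-t$ is $\omega_0$-psh. Its limit is independent of $\operatorname{Im}\zeta$, hence convex in $\tau$. For $\pm\tau>0$, this limit equals
$$\psi(y_\pm)+2\log\cosh(\tau/2)+\log2,$$
where $y_\pm$ are the two points of $D$ in the fiber. Continuity at $\tau=0$ gives $\psi(y_+)=\psi(y_-)$.

The convergence in $L^1(\mu_j)$ now follows from Step 1 and Lemma 2.2.

**Step 5.** By Hartogs' lemma, $\varphi_j\le\psi+f(t)+o(1)$ on $\{-R\le t\le-1/R\}$. On $\{t\le-R\}$, the maximum principle on small discs gives $\varphi_j\le\psi+f(-R)+o(1)$.

Each fiber of $X\setminus D\to Z$ is affine and has no isolated points, and $\varphi_j-t$ is psh on it. So the maximum principle on the fibers gives
$$\varphi_j\le\psi+f(-1/R)+1/R+o(1)\quad\text{on }\{t\ge-1/R\}.$$
Letting $R\to\infty$ completes the proof of (a).

**Step 6.** We apply one step of the Ricci iteration. Define $\tilde\varphi_j$ by
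$$\operatorname{MA}(\tilde\varphi_j)=e^{L_j(\varphi_j)-\varphi_j}\mu_j,\qquad\int(\tilde\varphi_j-\varphi_j)\operatorname{MA}(\tilde\varphi_j)=0 .$$
A KEE potential is unchanged by this operation. By Lemmas 2.2 and 2.3, the functions $\tilde\varphi_j$ are uniformly bounded. Concavity of $E_j$ gives $E_j(\tilde\varphi_j)\ge E_j(\varphi_j)$, and Jensen's inequality gives $L_j(\tilde\varphi_j)\le L_j(\varphi_j)$.

By (2), both differences tend to zero. So (a) applies to $\tilde\varphi_j$ and produces a potential $\tilde\psi$, with
$$\int(\tilde\psi-\psi)e^{-\psi}\nu=0,\qquad\int e^{-\tilde\psi}\nu=\int e^{-\psi}\nu .$$
The equality case of Jensen's inequality forces $\tilde\psi=\psi$. Now (a) gives the upper bound in (b), and Lemma 2.3 gives the lower bound. ∎

Let $g$ be an automorphism of $X$ preserving the classes of $H$ and $D$. Write $g^*\omega_0=\omega_0+dd^c\gamma_0$ and $g^*\chi=\chi+dd^c\gamma_1$, and set
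$$g\cdot\varphi:=\varphi\circ g+\gamma_0+\beta\gamma_1 .$$
This action is defined up to constants and preserves differences of energies. Since $f$ is Lipschitz,
$$g\cdot u_\beta(\psi)=u_\beta(g\cdot\psi)+O(\beta),\tag{3.3}$$
where the right side is formed with the boundary $g^*D$.

**Corollary 3.2.** *Let the boundary be fixed, and let $\psi$ be a twisted Kähler–Einstein potential. Assume that a group $G\subset\operatorname{Aut}(X,D)$ acts transitively on the twisted Kähler–Einstein metrics. If $\varphi_j$ are KEE potentials, then $\operatorname{osc}(g_j\cdot\varphi_j-u_j(\psi))\to0$ for suitable $g_j\in G$.*

*Proof.* Each element of $G$ changes $\mathcal D_j$ by a constant. This constant vanishes because $\mathcal D_j$ has a minimum.

Put $\rho(\varphi):=\inf_{g\in G}J(g\cdot\varphi)$, which is continuous in the sup norm. On the geodesic from $u_j(\psi)$ to $\varphi_j$, we have $\mathcal D_j\le m+c_r+o(1)$. Consider any sequence of points on these geodesics on which $\rho$ is bounded. By Theorem 3.1 (3a), transitivity and (3.3), it satisfies $\limsup\rho\le J_*(\psi)$.

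Hence $\rho$ never reaches $J_*(\psi)+1$ on the $j$-th geodesic when $j\gg0$. So $\rho(\varphi_j)$ is bounded, and Theorem 3.1 (3b) applies to suitable translates along every subsequence. ∎

## 4. On the Gromov–Hausdorff limits

We now turn uniform convergence of potentials into metric convergence.

**Theorem 4.1.** *Let $\omega_j=\theta_j+dd^c\varphi_j$ be KEE metrics, and let $\omega_Z=\omega_0+dd^c\psi$ be twisted Kähler–Einstein. If $\|\varphi_j-u_j(\psi)\|_\infty\to0$, then the conclusions of Theorem 1.2 (1) hold.*

*Proof.* There are four steps.

**Step 1.** Assume $r=1$. In a fiber chart, write $\omega_0=dd^c\phi_0$. The potential $\phi_j:=\phi_0+\varphi_j-t$ of $\omega_j$ converges uniformly to the smooth strictly psh function
$$\phi_\infty=\phi_0+\psi+2\log\cosh(\tau/2)+\log2 .$$
The Ricci form of $|s_j|^{-2}\Omega$ is $\omega_0$, and $\beta_j^{-1}\int\theta_j^d$ has a positive limit. So in the coordinates $(z,\zeta)$, the KEE equation reads
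$$\det\big((\phi_j)_{a\bar b}\big)=e^{-\phi_j+h_j},$$
where $h_j(z)$ is a convergent sequence of pluriharmonic functions.

Savin's theorem [Sa] says that a solution which is sufficiently $C^0$-close to a smooth elliptic solution is $C^{2,\alpha}$-close to it in the interior. We apply it to $\phi_j-h_j$. Schauder estimates then give $\phi_j\to\phi_\infty$ in $C^\infty_{\rm loc}$.

We have $d\zeta=\beta_j\,dw/w$, and $(\phi_\infty)_{\zeta\bar\zeta}=1/2$ at $\zeta=0$. This proves both statements on smooth convergence.

**Step 2.** Let $r$ be arbitrary. If $r\ge2$, set $M:=Z^\circ\times(-\infty,0)$, with the product of $\omega_Z$ and $\frac12f''dt^2$. If $r=1$, set $M:=(\tilde Z^\circ\times\mathbb R)/(\iota,-1)$, extending the metric evenly across $t=0$. The completion of $M$ is $Y(\omega_Z)$.

Let $\sigma$ be the probability measure on $M$ induced by $e^{-\psi}\nu\otimes e^{t-f}dt$, and put $\sigma_j:=\operatorname{MA}(\varphi_j)$. In the charts, the densities of $\sigma_j$ converge locally uniformly. Also, $\omega_j$ converges weakly to
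$$\omega_\infty:=\omega_Z+f''\sqrt{-1}\,d\zeta\wedge d\bar\zeta .$$

By [Da], the complement of the boundary is geodesically convex, and the theorems of Myers and Bishop–Gromov hold. So a subsequence of $(X,\omega_j,\sigma_j)$ converges to a compact metric measure space $(Y,\sigma_Y)$, whose measure has full support. It suffices to identify $Y$.

Let $v_j$ be uniformly bounded $1$-Lipschitz functions on $(X,\omega_j)$. For every smooth vector field $\xi$ in a chart, we have $|dv_j(\xi)|^2\le|\xi|^2_{\omega_j}$. Hence $v_j$ is bounded in $W^{1,2}_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to a function $v$ with $|dv(\xi)|\le|\xi|_{\omega_\infty}$.

The limit $v$ is independent of $\operatorname{Im}\zeta$ and constant on the fibers of $D\to\tilde Z$. It is therefore a $1$-Lipschitz function on $M$. For $r=1$, the fiber charts give this across $t=0$ as well.

Choose a dense sequence $y_l\in Y$, and embed $Y$ in $\mathbb R^{\mathbb N}$ by the functions $\operatorname{dist}_Y(y_l,\cdot)$. Apply the preceding argument to the distance functions from points $x_{l,j}\to y_l$. Their limits define a map $\Theta$ on $M$ with $\Theta_*\sigma=\sigma_Y$. Thus
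$$\Theta\colon M\to Y$$
is $1$-Lipschitz and has dense image. In the charts, $\operatorname{dist}_j$ converges in measure to $\operatorname{dist}_Y\circ(\Theta\times\Theta)$.

**Step 3.** Call $G\in C^\infty(M)$ *admissible* if it is supported over a compact subset of $Z^\circ$, and $\partial_tG$ vanishes when $|t|$ is small or large. Such a function defines a smooth function $G_j:=G(\eta,t)$ on $X$ for $j\gg0$. If $r=1$, we use here the lift of $\eta$ to $\tilde Z^\circ$ near $D$. We claim that
$$\big\|\,|dG_j|_{\omega_j}-|dG|(\eta,t)\,\big\|_{L^2(\sigma_j)}\to0.\tag{4.1}$$

Put $u_j:=u_j(\psi)$ and $\tilde\omega_j:=\theta_j+dd^cu_j$. Formula (2.1) gives
$$-C\tilde\omega_j\le dd^cG_j\le C\tilde\omega_j,\qquad|dG_j|^2_{\tilde\omega_j}\le(1-K\beta_j)^{-1}|dG|^2(\eta,t).$$
Integration by parts gives
$$\int\sqrt{-1}\,\partial G_j\wedge\bar\partial G_j\wedge(\omega_j^{d-1}-\tilde\omega_j^{d-1})=-\sum_{l=0}^{d-2}\int(\varphi_j-u_j)(dd^cG_j)^2\wedge\omega_j^l\wedge\tilde\omega_j^{d-2-l}.$$
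The right side is bounded by $C\|\varphi_j-u_j\|_\infty\int\theta_j^d$ in absolute value. In the same way, $\int G_j\,(\sigma_j-\operatorname{MA}(u_j))\to0$ for every admissible $G$. Since $|dG|^2$ is also admissible, we obtain
$$\limsup\int|dG_j|^2_{\omega_j}\,\sigma_j\le\int_M|dG|^2\sigma.\tag{4.2}$$

In a logarithmic chart, take a lift $\xi$ of $\nabla G$ with $|\xi|_{\omega_\infty}=|dG|$. Put $a:=|dG_j|_{\omega_j}$, $b:=|\xi|_{\omega_j}$ and $c:=|dG|$. Then $ab\ge c^2-o(1)$, so $a+b\ge2c-o(1)$.

For a cutoff function $\kappa(y,t)\ge0$, weak convergence of $\omega_j$ gives $\int\kappa b^2\sigma_j\to\int\kappa c^2\sigma$. By the Cauchy–Schwarz inequality,
$$\liminf\int\kappa\,ac\,\sigma_j\ge\int\kappa c^2\sigma .$$
A partition of unity gives the same inequality with $\kappa=1$. Together with (4.2), this proves (4.1).

**Step 4.** The proof of the segment inequality [CC] applies on the geodesically convex set $X\setminus D_j$. It yields
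$$\iint\big(|G_j(p)-G_j(p')|-\operatorname{dist}_j(p,p')\big)_+\,\sigma_j\otimes\sigma_j\le C\int(|dG_j|_{\omega_j}-1)_+\,\sigma_j ,$$
with $C$ independent of $G$. By (4.1), we get
$$\iint\big(|G(p)-G(p')|-\operatorname{dist}_Y(\Theta p,\Theta p')\big)_+\,\sigma\otimes\sigma\le C\int(|dG|-1)_+\,\sigma.\tag{4.3}$$

Every bounded $1$-Lipschitz function on $M$ is a locally uniform limit of admissible functions for which the right side of (4.3) tends to zero. To construct them, first smooth the function. Next, compose it with a contraction of the interval which is close to the identity and locally constant for $|t|$ small or large, and which is odd if $r=1$. Finally, multiply by a cutoff function on $Z^\circ$ with small Dirichlet energy. The usual $\log(-\log)$ cutoffs have this property, since $\psi$ is bounded and $Z\setminus Z^\circ$ is analytic.

Applying this to truncated distance functions on $M$ gives $\operatorname{dist}_M\le\operatorname{dist}_Y\circ(\Theta\times\Theta)$. Thus $\Theta$ is an isometric embedding with dense image, and $Y=Y(\omega_Z)$. ∎

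## 5. Pairs with critical bases, I

For a surface in Theorem 1.1, the twisted Kähler–Einstein metrics are the quotients of the $\iota$-invariant round metrics on $D\simeq\mathbb P^1$. These are the metrics $\omega^a$, with potentials
$$\psi_a=2\log(a^{1/2}+a^{-1/2}|z|)-\log(1+|z|^2)+\mathrm{const}.$$
Neither $\int e^{-\psi_a}\nu$ nor $\mathcal D_0(\psi_a)$ depends on $a$. So one choice of the constant gives $E_0(\psi_a)=c_1$ for all $a$.

**Theorem 5.1.** *Let $(X,D)$ be of type* (I.9B.$n$)*, where either $n\ge3$ or no $z_i$ lies in $\{0,\infty\}$. Then* (1.1) *has a unique positive solution $a_0$, and any KEE potentials $\varphi_j$ satisfy $\operatorname{osc}(\varphi_j-u_j(\psi_{a_0}))\to0$.*

*Proof.* Put $F(a):=\sum_i\psi_a(z_i)$. The $z_i$ are distinct, so our assumption makes $F$ strictly convex and proper in $\log a$. Its derivative in $\log a$ is the left side of (1.1). Thus $a_0$ exists and is the unique minimizer of $F$. In four steps, we show that $\beta F/4$ is the next term of the Ding functional.

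**Step 1.** Write $X\to X'$ for the blowup of the pair of type (I.4B). Primes will denote objects on $X'$, and $\beta=\beta_j$. Since the blowup is crepant for the reduced boundaries, we can choose the data so that
$$|s|^{-2}\Omega=|s'|^{-2}\Omega',\qquad\ell:=\log(|s'|^2/|s|^2)\le0 .$$
The function $\ell$ has logarithmic poles along the exceptional curves. We have
$$t'=t+\beta\ell,\qquad\mu'_\beta=e^{\beta\ell}\mu_\beta,\qquad\nu'=\nu .$$
The anti-log-canonical volumes are $V'=4\beta+4\beta^2$ and $V=V'-n\beta^2$.

For $v\in\mathcal P(\theta'_\beta)$, put $v^\flat:=P(v-\beta\ell)\in\mathcal P(\theta_\beta)$ and
$$\Lambda(v):=V'E'(v)-VE(v^\flat).$$
By Proposition 2.1 (3), the derivative of $\Lambda$ at $v$ is
$$\lambda_v:=V'\operatorname{MA}'(v)-V\operatorname{MA}(v^\flat).$$
By the contact inequality, this is a positive measure of mass $n\beta^2$. So $\Lambda$ is increasing and $n\beta^2$-Lipschitz in the sup norm. Also $\Lambda(0)\le0$, because $0^\flat\ge0$.

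The pair $(X',D')$ has KEE metrics for all small $\beta$ [CR]. By Corollary 3.2 with $G=\mathbb C^*$, it has KEE potentials $v_a=v_{a,j}$ such that
$$E'(v_a)=0,\qquad\|v_a-u'_j(\psi_a)\|_\infty\to0 .$$
Put $m'_j:=\min\mathcal D'_j$. This tends to $m+c_1$.

**Step 2.** We claim that, for fixed $a,b>0$,
$$\Lambda(v_a)-\Lambda(v_b)=\beta^2\big(F(a)-F(b)+o(1)\big).\tag{5.1}$$

Let $v=u'_j(\psi)$, with $\psi$ smooth and strictly $\omega_0$-psh. Choose small disjoint discs $U_i\ni z_i$. Choose functions $\gamma_i\le0$, compactly supported in $U_i$, which are smooth except for a pole $\log|z-z_i|^2$ in a local coordinate.

By (2.1), the function $v+\beta\sum\gamma_i-\beta\ell$ is $\theta_\beta$-psh for small $\beta$. It lies below $v-\beta\ell$, and hence below $v^\flat$. So $v^\flat=v-\beta\ell$ away from the supports of the $\gamma_i$.

Thus $\lambda_v$ is supported over $\bigcup U_i$. By Stokes' theorem, its mass over $U_i$ is $-\beta^2$ times the self-intersection of the $i$-th exceptional curve, which is $\beta^2$.

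Integrate this along the segment between two such potentials $\psi$ and $\tilde\psi$, and then shrink the discs. We get
$$\beta^{-2}\big(\Lambda(u'_j(\psi))-\Lambda(u'_j(\tilde\psi))\big)\longrightarrow\sum_i(\psi-\tilde\psi)(z_i).$$
Uniform approximation and the Lipschitz bound for $\Lambda$ now give (5.1).

**Step 3.** Since $v_a^\flat+\beta\ell\le v_a$, we have the upper bound
$$\mathcal D_j(v_a^\flat)\le m'_j+\Lambda(v_a)/V\le m+c_1+o(1).\tag{5.2}$$
Conversely, let $\phi_j\in\mathcal P(\theta_j)$ satisfy $\|\phi_j-u_j(\psi_a)\|_\infty\to0$. We claim that
$$\mathcal D_j(\phi_j)\ge m'_j+\Lambda(v_a)/V-o(\beta).\tag{5.3}$$

Fix $\varepsilon>0$, and put
$$v:=\max\{\phi_j+\beta\ell,\ v_a-\varepsilon\}\in\mathcal P(\theta'_j).$$
Since $0\le f'\le1$, we have $\beta\ell\le f(t')-f(t)\le0$. Therefore $v\le v_a+o(1)$, and for $j\gg0$,
$$\{\phi_j+\beta\ell<v\}\subset\{\beta\ell<-\varepsilon/2\}.$$
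The exceptional curves meet $D$ transversally, so the latter set has $\mu_j$-mass exponentially small in $1/\beta$. Hence $L_j(\phi_j)\ge L'_j(v)-o(\beta)$.

On the other hand, $\phi_j\le v^\flat$, $\ \Lambda(v)\ge\Lambda(v_a)-n\beta^2\varepsilon$, and $E'(v)\le o(1)$. It follows that
$$E(\phi_j)\le\frac{V'E'(v)-\Lambda(v)}V\le E'(v)-\frac{\Lambda(v_a)}V+C\varepsilon\beta+o(\beta).$$
Since $\mathcal D'_j(v)\ge m'_j$ and $\varepsilon$ is arbitrary, (5.3) follows.

**Step 4.** Join $v^\flat_{a_0}$ to $\varphi_j$ by a geodesic. By convexity, the bounds in (5.2) with $a=a_0$ hold for $\mathcal D_j$ all along it.

Take any sequence of points on these geodesics with bounded $J$, and normalize their suprema. Theorem 3.1 (3) associates to a subsequence some $\psi_a$, up to a constant. Apply (5.3) to the potentials given by (3b). By (5.1) and (5.2), we get $F(a)\le F(a_0)$. So $a=a_0$, and $J$ tends to $J_*(\psi_{a_0})$ along the sequence.

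This applies to the initial points $v^\flat_{a_0}$, which are uniformly bounded. By continuity, $J$ then stays below $J_*(\psi_{a_0})+1$ on the whole geodesic for $j\gg0$. So the argument also applies to the end points $\varphi_j$, and (3b) gives the theorem. ∎

## 6. Pairs with critical bases, II

Here we establish the three-dimensional counterexample.

**Theorem 6.1.** *The threefold in Theorem 1.2 (3) has all the properties stated there.*

*Proof.* We place $D$ in a smooth isotrivial degeneration and argue in five steps.

**Step 1.** For $c\in\mathbb C$, let $D'_c\subset(\mathbb P^1)^3$ be the divisor of tridegree $(1,1,2)$ defined by
$$F_c:=x(1+w^2)+yw+c\,xyw^2 .$$
The maps $g_b(x,y,w):=(bx,by,w)$ satisfy $F_c\circ g_b=bF_{bc}$.

The homogeneous equation of $D'_0$ is $x_1y_0(w_0^2+w_1^2)+x_0y_1w_0w_1=0$. The two quadratic forms have simple zeros and no common zero, so $D'_0$ is smooth by the Jacobian criterion. Hence $D'_c$ is smooth for small $c$, and then for all $c$.

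Every $D'_c$ contains the center of the blowup. Its strict transform $D_c\simeq D'_c$ moves in a fixed linear system on $X$, and $D=D_1$. The maps $g_b$ lift to $X$. The divisor $H$ is the pullback of $\mathcal O(1,1)$ from $Z=\mathbb P^1_x\times\mathbb P^1_y$, and we take for $\omega_0$ the product Fubini–Study form.

The threefold $X$ is toric. The class $H+\beta D$ is ample for small $\beta$, with polytope
$$\Delta_\beta=\{0\le p_1,p_2\le1+\beta,\quad0\le p_3\le2\beta,\quad p_2\le1+p_3\}.$$
So every $(X,D_c)$ is asymptotically log Fano with $r=1$. A superscript $c$ will indicate the boundary $D_c$.

**Step 2.** Use the coordinates $(z_0:z_1:z_2:z_3)=(1:x:y:xy)$ on $Z$. The Stein factorization of $D_c\to Z$ is
$$\tilde Z_c=\{z_0z_3=z_1z_2,\quad u^2=z_2^2-4z_1^2-4cz_1z_3\}\subset\mathbb P^4 .$$
The curves contracted by $D_c\to\tilde Z_c$ are the $(-2)$-curves over $\{z_1=z_2=cz_3=0\}$. Thus $\tilde Z_c$ has one node for $c\ne0$, and $\Sigma:=\tilde Z_0$ has two.

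The quadrics defining $\Sigma$ are simultaneously diagonalizable. Their pencil has four singular members, of coranks $2,1,1,1$. Such a surface has a Kähler–Einstein orbifold metric [MM, OSS].

The group $\operatorname{Aut}^0(\Sigma)$ fixes these four members, so it is $\mathrm{SO}(2,\mathbb C)=\{g_b\}$. By [BBEGZ], the $g_b$ with $b>0$ act simply transitively on the Kähler–Einstein metrics. The involution $\iota$ commutes with this action and has order two, so it fixes each of the metrics. Fix a corresponding twisted Kähler–Einstein potential $\psi_0$ for $(X,D_0)$.

For $c\ne0$, our family is a non-product special test configuration of $\tilde Z_c$. Its Futaki invariant vanishes, since $\Sigma$ is Kähler–Einstein. By [Be16], $\tilde Z_c$ has no Kähler–Einstein metric. So $(X,D_c)$ has no twisted Kähler–Einstein metric.

We also need
$$m(D_c)\ge m(D_0)\qquad(c>0).\tag{6.1}$$
This is an instance of a known principle (cf. [LC]), and we include the argument. Given $\psi\in\mathcal P(\omega_0)$ on $Z$, solve the homogeneous Monge–Ampère equation on $Z\times\{|b|\le c\}$ with boundary values $\psi\circ g_{b/c}$. Call the solution $\Psi_b$.

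The function $E_0(\Psi_b)$ is harmonic in $b$, and $-\log\int_{D_b}e^{-\Psi_b}\nu^b$ is subharmonic by [Bn09]. On the boundary circle, $\mathcal D^b_0(\Psi_b)=\mathcal D_0^c(\psi)$. Therefore $\mathcal D^0_0(\Psi_0)\le\mathcal D^c_0(\psi)$, which proves (6.1).

**Step 3.** For $0<c\le1$, we have the exact formula
$$\mathcal D^1_\beta(\varphi)=\mathcal D^c_\beta(g_c\cdot\varphi)+\kappa_\beta\log c^{-2},\qquad\kappa_\beta=\frac{\beta(\beta+3)}{6(3\beta+4)}>0.\tag{6.2}$$

To see this, let $\phi$ be the weight on $\mathbb C^3$ of the metric defined by $\varphi$, so that
$$e^{-\varphi}\mu^1_\beta=\beta e^{-\phi}|F_1|^{2\beta-2}|dx\,dy\,dw|^2 .$$
The pullback of this measure by $g_c$ has the same form, with $F_c$ in place of $F_1$ and with weight $\phi\circ g_c-(1+\beta)\log c^2$.

Composing with $g_c$ adds $(\bar p_1+\bar p_2)\log c^2$ to the energy, where $\bar p$ is the barycenter of $\Delta_\beta$. As in [F19, §3], one computes
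$$\bar p_1=\frac{1+\beta}2,\qquad\bar p_2=\frac{4\beta^2+9\beta+6}{3(3\beta+4)} .$$
This gives (6.2) with $\kappa_\beta=1+\beta-\bar p_1-\bar p_2$.

**Step 4.** Form the model potential of $\psi_0$ with the boundary $D_c$ for $c=\beta$, and transport it to $(X,D_1)$ by $g_\beta^{-1}$. Call the result $\phi_\beta$. By Theorem 3.1 (1) and (6.2), $\mathcal D^1_\beta(\phi_\beta)\to m(D_0)+c_1$. Put
$$S_\beta:=\{\varphi\in\mathcal P(\theta_\beta):\mathcal D^1_\beta(\varphi)\le\mathcal D^1_\beta(\phi_\beta)\},\qquad\rho(\varphi):=\inf_{0<c\le1}J(g_c\cdot\varphi).$$
The set $S_\beta$ is path connected by Proposition 2.1 (2).

*Claim.* Let $\beta_j\to0$, $\varphi_j\in S_{\beta_j}$ and $b_j\in(0,1]$, and assume that $J(g_{b_j}\cdot\varphi_j)$ is bounded. Then
$$b_j\to0,\qquad\beta_j\log b_j\to0,\qquad\limsup\rho(\varphi_j)\le J_*(\psi_0).$$

To prove the claim, pass to a subsequence with $b_j\to c$. We apply Theorem 3.1 to the moving boundaries $D_{b_j}$. With (6.1) and (6.2), it gives
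$$m(D_0)+c_1\le m(D_c)+c_1\le\liminf\mathcal D^{b_j}_{\beta_j}(g_{b_j}\cdot\varphi_j)\le\limsup\mathcal D^1_{\beta_j}(\varphi_j)\le m(D_0)+c_1 .$$
Equality holds throughout, so $\kappa_{\beta_j}\log b_j\to0$. By Theorem 3.1 (3), the pair $(X,D_c)$ has a twisted Kähler–Einstein potential $\psi$. Hence $c=0$ by Step 2.

Choose $b>0$ with $g_b\cdot\psi=\psi_0$ up to a constant. Then $bb_j\le1$ for $j\gg0$. By (3a) and (3.3), $\limsup J(g_{bb_j}\cdot\varphi_j)\le J_*(\psi_0)$. This proves the claim.

Put $R:=J_*(\psi_0)+1$. For small $\beta$, the claim shows that $\rho(\phi_\beta)<R$ and that $\rho$ omits the value $R$ on $S_\beta$. By connectedness, $\rho<R$ on $S_\beta$.

Applying the claim again, we see that for small $\beta$ every $\varphi\in S_\beta$ satisfies $J(g_c\cdot\varphi)<R$ for some $c\in[e^{-1/\beta},1]$. So $J$ is bounded on $S_\beta$ for each fixed small $\beta$. By Proposition 2.1 (1), a KEE metric exists.

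**Step 5.** Let $\varphi_j$ be any KEE potentials with $\beta_j\to0$. They lie in $S_{\beta_j}$. By Step 4 and Theorem 3.1 (3b), a subsequence satisfies
$$\operatorname{osc}\big(g_{b_j}\cdot\varphi_j-u_j^{b_j}(\psi_0)\big)\to0,\qquad b_j\to0,\qquad\beta_j\log b_j\to0$$
for suitable $b_j$. Theorem 4.1, applied to $g_{b_j}^*\omega_{\beta_j}$, gives the stated Gromov–Hausdorff limit.

The same estimate shows that, locally on $\mathbb C^3$, the metric $\omega_{\beta_j}$ has a potential of the form
$$\log(b_j^2+|x|^2)+\log(b_j^2+|y|^2)+O(1).$$
Hence any limit current dominates $2\pi([x=0]+[y=0])$. The two currents are cohomologous, so they are equal. Neither limit depends on the subsequence. ∎

## 7. Proof of Theorem 1.2

(1) Let $\psi$ be a potential of $\omega_Z$. Normalize the KEE potentials by $\sup(\varphi_j-u_j(\psi))=0$. After passing to a subsequence, $\varphi_j\to\psi+c$ in $L^1(X)$ for some constant $c$.

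Suppose that $J(\varphi_j)\to\infty$, and fix $R>0$. On the geodesic from $u_j(\psi)$ to $\varphi_j$, take the point $\varphi_{j,R}$ with energy $E_j(u_j(\psi))-R$. Then
$$\varphi_j\le\varphi_{j,R}\le u_j(\psi),\qquad\mathcal D_j(\varphi_{j,R})\le m+c_r+o(1).$$
Theorem 3.1 (3a) gives a potential $\psi_R$ with $E_0(\psi_R)=E_0(\psi)-R$ and $\psi+c\le\psi_R+f(0)$. This is impossible for $R>f(0)-c$.

So $J(\varphi_j)$ is bounded, and Theorem 3.1 (3b) applies. The potential it produces differs from $\psi$ by a constant, since $\omega_{\beta_j}\to\eta^*\omega_Z$. The assertion follows from Theorem 4.1.

(2) The first case is Theorem 5.1. In the other cases, $\mathbb C^*$ acts on $(X,D)$ and permutes the metrics $\omega^a$ transitively, so Corollary 3.2 applies. The cylinders and the Gromov–Hausdorff limit are then given by (1).

(3) For $d=3$, this is Theorem 6.1. For $d>3$, take the product with $\mathbb P^{d-3}$. Products with Fubini–Study metrics are KEE, and by Proposition 2.1 (2) every KEE metric is such a product. Each limit current therefore dominates the current of integration along a divisor. In particular, it is not the pullback of a twisted Kähler–Einstein metric. ∎

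**Remark 7.1.** As $a\to0$, the term $\beta F(a)/4$ of §5 grows linearly in $-\log a$. The slope is $(n-2)\beta/4$ if some $z_i$ equals $0$, and $n\beta/4$ otherwise. These are the first-order terms of $\delta-1$ in the two formulas of [F19]. Thus the delta-invariant records the smaller slope of $F$ at infinity, and the limit metric is its minimizer.
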